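# The optimal lower bound for the number of resonances of star-shaped and symmetric obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Melrose proved in 1984 that an obstacle in $\mathbb R^d$, $d$ odd, has at most $Cr^d$ scattering resonances of modulus at most $r$. The best general lower bound is $cr^{d-1}$. We prove the optimal bound $cr^3$ for every obstacle in $\mathbb R^3$ that is star-shaped with respect to a ball, and in particular for every convex body. We also prove it for all centrally symmetric obstacles, all bodies of revolution, and almost every small thickening of an arbitrary smooth obstacle. There are extensions to higher odd dimensions and to Schrödinger operators, including every nonzero real radial potential.

## 1. Introduction

Throughout, $d\ge3$ is odd. An *obstacle* $\mathcal O\subset\mathbb R^d$ is the closure of a nonempty bounded open set with Lipschitz boundary, such that $\Omega=\mathbb R^d\setminus\mathcal O$ is connected. Let $P$ be the Dirichlet or Neumann Laplacian on $\Omega$. The cut-off resolvent of $P$ continues meromorphically from $\operatorname{Im}\lambda>0$, where $R(\lambda)=(P-\lambda^2)^{-1}$, to $\mathbb C$. Its poles are the *resonances*. Let $N(r)$ count those with $|\lambda|\le r$, with multiplicity.

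The bound $N(r)=O(r^d)$ is due to Melrose [M]; see [SZ1] for the generality used here. The matching lower bound

$$\liminf_{r\to\infty} r^{-d}N(r)>0 \tag{$\star$}$$

is a long-standing open problem.

### Previous results

- For general smooth obstacles, the best known bound is $N(r)\ge cr^{d-1}$, by Lax–Phillips [LP] and Beale [B]. The asymptotics of Sjöstrand–Zworski [SZ2] for a class of strictly convex obstacles also count on the order of $r^{d-1}$ resonances.
- The bound $(\star)$ is known for balls [Z1, St2] and under certain trapping assumptions [St1]. To my knowledge, balls were the only specific convex obstacles known to satisfy even $\limsup \log N(r)/\log r=d$; see the introduction of [C3]. Christiansen [C2] proved this weaker property for generic star-shaped obstacles.
- In even dimensions, Christiansen [C4] proved the analogue of $(\star)$ for all smooth obstacles. Her proof uses a wave-trace singularity that is not available in odd dimensions.

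For $P=-\Delta+V$, with $V\ne0$ real, bounded and compactly supported, $N(r)=O(r^d)$ by [Z2]. The bound $(\star)$ is called "one of the main open problems in this area" in [CH]. It is known for radial potentials that are $C^2$ on a ball and jump at its boundary [Z1]. For potentials of one sign the known bound is $cr^{d-1}$ [LP, V]. Maximal growth is known for generic potentials, in several senses [CH, DV, Cu]. Complex potentials may have no resonances at all [C5].

### New results

Some statements use the following condition, which is automatic for $d=3,7,11,\dots$

> **(V)** Either $d\equiv3\pmod 4$, or $\mathcal O$ contains a ball $B$ with $|\mathcal O|\le(3/2)^d|B|$.

**Theorem 1.** *For either boundary condition, $(\star)$ holds in each of the following cases.*

*(a) $\mathcal O$ is star-shaped with respect to every point of some ball, and (V) holds.*

*(b) $\mathcal O=-\mathcal O$, and (V) holds.*

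*(c) $\mathcal O$ is invariant under all rotations of the $(x_1,x_2)$-plane.*

The star-shaped class contains all convex bodies and all sets $\{t\omega:0\le t\le g(\omega)\}$ with $g$ positive and Lipschitz on $\mathbb S^{d-1}$. In particular, **every convex body in $\mathbb R^3$ satisfies $cr^3\le N(r)\le Cr^3$ for all large $r$.** Parts (b) and (c) need no assumption on topology or trapping.

**Theorem 2.** *Let $\mathcal O$ be any smooth obstacle satisfying (V), and put $\mathcal O_\delta=\{x:\operatorname{dist}(x,\mathcal O)\le\delta\}$. There is $\delta_0>0$ such that $(\star)$ holds for $\mathcal O_\delta$, with either boundary condition, for all $\delta\in[0,\delta_0]$ outside a set of Hausdorff dimension zero.*

**Theorem 3.** *Let $d\ge3$ be odd and let $V$ be real, bounded and compactly supported. Then $(\star)$ holds for $-\Delta+V$ in each of the following cases.*

*(a) $V$ is even and of one sign, and $|V|\ge c>0$ on some ball.*

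*(b) $V$ is radial and nonzero.*

I do not prove $(\star)$ for every obstacle or every real potential. Nor do I remove (V) when $d\equiv1\pmod4$.

### Method

Rondi and Sini [RS] study high-frequency stability in scattering by splitting spherical harmonics at a degree proportional to the frequency $k$, using Hankel function estimates uniform in order and argument. This reduces the far-field operator to a matrix of size $O(k^{d-1})$ with an exponentially small tail. We apply that idea at complex frequencies (Lemmas 4 and 10). Related estimates underlie the upper bounds in [Z2, St2].

On the imaginary axis, the scattering determinant is a product $\prod(1+\mu_j)$ with real $\mu_j$ that depend monotonically on the obstacle [LP, B]. Christiansen [C3] used this structure to bound related determinants from below in even dimensions, where no factor can be small. In odd dimensions, the factors with $\mu_j$ near $-1$ could cancel all the growth.

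The main new ingredient, Lemma 8, is a strict form of monotonicity that excludes this cancellation at suitable frequencies. The resulting growth is incompatible with the Weyl law unless there are $cr^d$ zeros (Proposition 6).

## 2. The scattering matrix

For $g\in L^2(\mathbb S^{d-1})$ and $\operatorname{Im}\lambda>0$, put

$$v_g(x)=\int_{\mathbb S^{d-1}}e^{i\lambda x\cdot\omega}g(\omega)\,d\omega .$$

Let $u_g=v_g+w_g$, with $w_g\in H^1(\Omega)$, solve $(\Delta+\lambda^2)u_g=0$ with the boundary condition. Let $\nu$ be the normal pointing out of $\mathcal O$, and put $Jg(\omega)=g(-\omega)$. The scattering matrix is $S(\lambda)=I+A(\lambda)$, where

$$\int_{\mathbb S^{d-1}}(A(\lambda)g)\,h=\frac{i\lambda^{d-2}}{2(2\pi)^{d-1}}\int_{\partial\mathcal O}\bigl(u_g\,\partial_\nu v_{Jh}-v_{Jh}\,\partial_\nu u_g\bigr). \tag{1}$$

We use two standard facts of black box scattering; see [DZ, Chapter 4] and [St2, §§2–3].

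**(F1)** $A$ continues meromorphically to $\mathbb C$ with trace class values. The matrix $S$ is unitary on $\mathbb R$ and, for obstacles, has no poles in $\operatorname{Im}\lambda\ge0$. The zeros of $s=\det S$ in $\operatorname{Im}\lambda>0$ are the complex conjugates of resonances, with multiplicity. For potentials the same holds, except for finitely many finite-rank poles in $\operatorname{Im}\lambda>0$, which change the count by $O(1)$.

**(F2)** (Christiansen [C1]; see [St2, (10)–(11)].) Transplant a black box operator to a large flat torus $\mathbb T$. Suppose that its number of eigenvalues below $x^2$ is $(2\pi)^{-d}|B_1|(|\mathbb T|-a)x^d+o(x^d)$, where $B_1$ is the unit ball. Write $s(x)=e^{-i\theta(x)}$ with $\theta$ continuous. Then

$$\theta(x)=Wx^d+o(x^d)\quad(x\to+\infty),\qquad W=(2\pi)^{1-d}|B_1|\,a. \tag{2}$$

By Weyl's law, $a=|\mathcal O|$ for obstacles and $a=0$ for potentials.

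Let $p_l\sim 2l^{d-2}/(d-2)!$ be the dimension of the spherical harmonics of degree $l$. Let $\Pi_l$ be the projection onto degrees $\ge l$. We write $\sigma_j$ for singular values.

**Lemma 4.** *For $\operatorname{Im}\lambda>0$, $|\lambda|\ge1$ and $l\ge0$,*

$$\|A(\lambda)\Pi_l\|\le m(\lambda)e^{-l},\qquad m(\lambda)=\bigl(1+(\operatorname{Im}\lambda)^{-2}\bigr)e^{C_0|\lambda|}.$$

*The constant $C_0$ is uniform over obstacles contained in a fixed ball.*

*Proof.* Take $\chi\in C_c^\infty(\{|x|<R_0\})$ equal to $1$ near that ball. Then

$$u_g=(1-\chi)v_g-R(\lambda)[\Delta,\chi]v_g,\qquad \|R(\lambda)\|\le(\operatorname{Im}\lambda)^{-2}.$$

By Green's formula, the boundary integral in (1) equals $-\int_\Omega u_g[\Delta,\chi]v_{Jh}$. It is therefore bounded by $C(1+(\operatorname{Im}\lambda)^{-2})\|v_g\|\,\|v_{Jh}\|$, with norms in $H^1(|x|<R_0)$.

If $g=\Pi_lg$, the Taylor terms of $e^{i\lambda x\cdot\omega}$ of degree at most $l-2$ contribute to neither $v_g$ nor $\nabla v_g$. The remaining terms are bounded by

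$$\sum_{k\ge\max(l-1,0)}\frac{(R_0|\lambda|)^k}{k!}\le e^{1-l+eR_0|\lambda|}.$$

Hence $\|v_g\|\le e^{C|\lambda|-l}\|g\|$ and $\|v_{Jh}\|\le e^{C|\lambda|}\|h\|$. ∎

Let $\mathcal H$ be a closed subspace reducing all $S(\lambda)$ and all $\Pi_l$, and let $p_l(\mathcal H)$ be the dimension of its degree $l$ part. For nondecreasing $F\ge0$, min–max gives

$$\sum_jF\bigl(\sigma_j(A(\lambda)|_{\mathcal H})\bigr)\le\sum_lp_l(\mathcal H)\,F\bigl(m(\lambda)e^{-l}\bigr). \tag{3}$$

Taking $F(t)=\log(1+t)$ gives $\log|\det S(\lambda)|_{\mathcal H}|\le C(1+\log m(\lambda))^d$. Since all powers of $\log\sin\varphi$ are integrable,

$$\int_0^\pi\log^+\bigl|\det S(Re^{i\varphi})|_{\mathcal H}\bigr|\,d\varphi\le CR^d\qquad(R\ge1). \tag{4}$$

Taking $F(t)=\min(1,t)$ gives

$$\sum_j\min\bigl(1,\sigma_j(A(i\tau))\bigr)\le C\tau^{d-1}\qquad(\tau\ge1). \tag{5}$$

## 3. Functions with few zeros

Call $f$ *admissible* if it is holomorphic near $\{\operatorname{Im}\lambda\ge0\}$ and $|f|=1$ on $\mathbb R$. Write $f(x)=e^{-i\theta_f(x)}$, with $\theta_f$ continuous and $\theta_f(0)\in[0,2\pi)$. Let $n_f(R)$ count the zeros with $\operatorname{Im}z>0$ and $|z|\le R$.

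**Lemma 5.** *Let $f$ be admissible, and let $z_1,\dots,z_n$ be these zeros. Put*

$$b(\lambda)=\prod_{j=1}^n\frac{\lambda-z_j}{\lambda-\bar z_j},\qquad M=\int_0^\pi\log^+|f(Re^{i\varphi})|\,d\varphi+R|\theta_f'(0)|+n .$$

*Then $f=be^{-iG}$, where $G=\sum a_k\lambda^k$ is holomorphic near $|\lambda|\le R$, the $a_k$ are real, and $a_0\in[0,2\pi)$. With an absolute constant $C$,*

$$|a_k|R^k\le CkM\quad(k\ge1),\qquad |\theta_f(x)-G(x)|\le2\pi(n+1)\quad(-R\le x\le R).$$

*Proof.* By reflection, $f/b$ is holomorphic and zero-free near the closed disc. It is unimodular on the diameter, which gives $G$. On the diameter,

$$G'(x)=\theta_f'(x)+\sum_j\frac{2\operatorname{Im}z_j}{|x-z_j|^2}.$$

This proves the second estimate, and also shows $a_1\ge\theta_f'(0)$.

Put

$$\psi(\varphi)=\log|(f/b)(Re^{i\varphi})|=\sum_{k\ge1} a_kR^k\sin k\varphi .$$

Each zero contributes at most $\int_0^{2\pi}\log(2R/|Re^{i\varphi}-z_j|)\,d\varphi=2\pi\log2$ to $\int_0^\pi\log(1/|b|)\,d\varphi$. Hence $\int_0^\pi\psi^+\le CM$. Also $\int_0^\pi\psi\sin\varphi=\frac\pi2a_1R\ge-CM$. Together these give $\int_0^\pi|\psi|\sin\varphi\le CM$. The first estimate now follows from $|\sin k\varphi|\le k\sin\varphi$. ∎

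Put $\varepsilon_d=\operatorname{Im}(i^d)=(-1)^{(d-1)/2}$.

**Proposition 6.** *Let $f$ be admissible, with*

$$\int_0^\pi\log^+|f(Re^{i\varphi})|\,d\varphi=O(R^d),\qquad \theta_f(x)=Wx^d+o(x^d).$$

*Suppose there is $\gamma>0$ such that, for every large $r$, some $\tau\in[r,2r]$ satisfies*

$$\log|f(i\tau)|\ge(\varepsilon_dW+\gamma)\tau^d .$$

*Then $\liminf_{R\to\infty} R^{-d}n_f(R)>0$.*

*Proof.* Fix $L\ge4$, and put $R=Lr$ and $n=n_f(R)$. The constants below do not depend on $L$. We need only consider large $r$ with $n\le r^d$, so that $M\le CR^d$ in Lemma 5.

Let $p$ be the Taylor polynomial of $G$ of degree $d$. For $|\lambda|\le2r$,

$$|G(\lambda)-p(\lambda)|\le CR^d\sum_{k>d}k(2/L)^k\le Cr^d/L .$$

It follows that

$$\sup_{0\le x\le r}|p(x)-Wx^d|\le C(n+r^d/L)+o(r^d).$$

Rescale by $r$ and use the equivalence of norms on polynomials of degree at most $d$. The same bound then holds on $|\lambda|\le2r$, with a larger $C$. Since $|b(i\tau)|\le1$,

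$$\log|f(i\tau)|\le\operatorname{Im}G(i\tau)\le\varepsilon_dW\tau^d+C(n+r^d/L)+o(r^d).$$

Thus $\gamma r^d\le C(n+r^d/L)+o(r^d)$. Choosing $L\ge4C/\gamma$ gives $n_f(Lr)\ge\min(1,\gamma/2C)\,r^d$ for all large $r$. ∎

**Lemma 7.** *Let $r\to\infty$ along a sequence, let $M_r\to\infty$, and let $f_r$ be admissible. Suppose that*

$$\int_0^\pi\log^+|f_r(4re^{i\varphi})|\,d\varphi+r|\theta_{f_r}'(0)|=O(M_r),\qquad n_{f_r}(4r)=o(M_r).$$

*Suppose also that $f_r(rz)\to1$ uniformly on a disc $D\subset\{\operatorname{Im}z>0,\ |z|<1\}$. Let $G_r$ be given by Lemma 5 with $R=4r$. Then $G_r(rz)=o(M_r)$ uniformly for $|z|\le3$.*

*Proof.* By Lemma 5, the functions $G_r(rz)/M_r$ form a normal family on $|z|<4$. The function

$$\operatorname{Im}G_r(rz)=\log|f_r(rz)|-\log|b_r(rz)|$$

has $L^1(D)$ norm $O(1+n_{f_r}(4r))=o(M_r)$. So every limit function is real on $D$, and hence constant. It vanishes at $0$. ∎

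## 4. The imaginary axis

Let $\lambda=i\tau$ with $\tau>0$, and put

$$E_U(v)=\int_U|\nabla v|^2+\tau^2|v|^2,\qquad q_{\mathcal O}(g)=E_{\mathcal O}(v_g)+E_\Omega(w_g).$$

For real $g,h$, Green's formula gives

$$\int_{\partial\mathcal O}(u_g\partial_\nu v_h-v_h\partial_\nu u_g)=\mp\bigl(E_{\mathcal O}(v_g,v_h)+E_\Omega(w_g,w_h)\bigr),$$

with the upper sign for Dirichlet and the lower for Neumann. Therefore (1) becomes

$$S(i\tau)=I+\alpha JK_{\mathcal O}(\tau),\qquad\langle K_{\mathcal O}(\tau)g,g\rangle=\frac{\tau^{d-2}}{2(2\pi)^{d-1}}\,q_{\mathcal O}(g), \tag{6}$$

where $\alpha=\mp\varepsilon_d$ is a fixed sign. The operator $K_{\mathcal O}(\tau)$ is nonnegative and has the same singular values as $A(i\tau)$. A change of variables gives

$$K_{\mathcal O}(\tau)=K_{\tau\mathcal O}(1). \tag{7}$$

**Lemma 8 (strict monotonicity).** *If the obstacle $\mathcal O'$ contains the closed $\delta$-neighbourhood of the obstacle $\mathcal O$, then*

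$$K_{\mathcal O'}(\tau)\ge\Bigl(1+\frac{\tau^2\delta^2}{d}\Bigr)K_{\mathcal O}(\tau).$$

*Proof.* Write $v=v_g$ and $w=w_g$. In the Dirichlet case,

$$q_{\mathcal O}(g)=\min\{E_{\mathbb R^d}(\phi):\phi\in H^1(\mathbb R^d),\ \phi=v\text{ on }\mathcal O\}.$$

Indeed, the function equal to $v$ on $\mathcal O$ and $-w$ on $\Omega$ is a competitor with energy $q_{\mathcal O}(g)$. It is orthogonal, in energy, to all variations, since these lie in $H^1_0(\Omega)$.

In the Neumann case,

$$q_{\mathcal O}(g)=\min\Bigl\{\int_{\mathbb R^d}|Y|^2+\tau^{-2}|\operatorname{div}Y|^2:\ Y,\operatorname{div}Y\in L^2,\ Y=\nabla v\text{ on }\mathcal O\Bigr\}.$$

The field equal to $\nabla v$ on $\mathcal O$ and $-\nabla w$ on $\Omega$ has matching normal components, so it is a competitor with energy $q_{\mathcal O}(g)$. A variation $Z$ vanishes on $\mathcal O$ and so has zero normal trace. Hence $\int_\Omega\nabla w\cdot Z+w\operatorname{div}Z=0$, which is the required orthogonality.

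Let $\mathfrak m$ be the uniform probability measure on the sphere $|y|=\delta$. Since $v$ is a superposition of the functions $e^{-\tau x\cdot\omega}$,

$$v*\mathfrak m=\Phi v,\qquad\Phi=\int\cosh(\tau y_1)\,d\mathfrak m(y)\ge1+\frac{\tau^2\delta^2}{2d}.$$

If $\phi$ is the minimizer for $\mathcal O'$, then $\Phi^{-1}\phi*\mathfrak m$ is a competitor for $\mathcal O$. The same holds for $Y$. Convolution with $\mathfrak m$ increases neither energy, so $q_{\mathcal O}(g)\le\Phi^{-2}q_{\mathcal O'}(g)$. ∎

For trace class $K\ge0$, let $\mu_1^\pm(K)\ge\mu_2^\pm(K)\ge\cdots$ be the positive eigenvalues of $\pm K^{1/2}JK^{1/2}$, padded with zeros. The nonzero eigenvalues of $JK$ are the nonzero numbers among $\mu_j^+(K)$ and $-\mu_j^-(K)$. The next lemma goes back to [LP].

**Lemma 9.** *We have $\mu_j^\pm(K)\le\sigma_j(K)$. If $0\le K'\le K$, then $\mu_j^\pm(K')\le\mu_j^\pm(K)$.*

*Proof.* Put $T=\pm K^{1/2}JK^{1/2}$, and define $T'$ likewise. The first claim follows from $T\le K$.

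For the second, write $K'^{1/2}=XK^{1/2}$ with $\|X\|\le1$, so that $T'=XTX^*$. Suppose the form of $T'$ is at least $t>0$ on the unit vectors of a subspace $F$. Then $X^*$ is injective on $F$, and the form of $T$ is at least $t$ on the unit vectors of $X^*F$. Apply min–max. ∎

Put $\xi(t)=\sqrt{1+t^2}-t\operatorname{arsinh}t$. This function is decreasing and concave on $[0,\infty)$, with $\xi(0)=1$. Let $t_0<2$ be its zero, and put

$$h_d=\frac4{(d-2)!}\int_0^{t_0}t^{d-2}\xi(t)\,dt>0 .$$

**Lemma 10.** *Let $B$ be a ball of radius $\rho$. Suppose that $K\geq 0$ is trace class and $\langle Kg,g\rangle\ge c\int_B|v_g|^2$ at $\lambda=i\tau$. Then, for each sign,*

$$\sum_j\log^+\mu_j^\pm(K)\ge\bigl(\tfrac12h_d\rho^d-o(1)\bigr)\tau^d\qquad(\tau\to\infty).$$

*The error depends only on $d$, $c$ and $\rho$.*

*Proof.* By Lemma 9 we may assume $\langle Kg,g\rangle=c\int_B|v_g|^2$. Translating $B$ by $x_0$ replaces $K$ by $UKU$, where $U$ is multiplication by $e^{-\tau x_0\cdot\omega}$. Since $UJU=J$, the operator $JUKU$ is similar to $JK$. So we may centre $B$ at $0$.

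On harmonics of degree $l$, we then have $J=(-1)^l$, and $K$ is the scalar

$$\kappa_l=c(2\pi)^d\int_0^\rho(\tau t)^{2-d}I_{l+d/2-1}(\tau t)^2\,t^{d-1}\,dt,$$

where $I_a$ is the modified Bessel function. Uniformly for $z\ge2$ and $0\le a\le3z$,

$$\log I_a(z)\ge z\,\xi(a/z)-C\log z .$$

To see this, keep one term $(z/2)^{a+2k}/(k!\,\Gamma(a+k+1))$ of the power series, with $k$ the integer nearest to $(\sqrt{a^2+z^2}-a)/2$, and apply Stirling's formula.

Restricting the integral to $\rho-1/\tau\le t\le\rho$ now gives

$$\log\kappa_l\ge2\tau\rho\,\xi(l/\tau\rho)-C\log\tau\qquad(0\le l\le t_0\tau\rho).$$

Multiply by $p_l$ and sum over even $l$, or over odd $l$. The resulting Riemann sum is $(\frac12h_d+o(1))(\tau\rho)^d$. ∎

By (6), Lemma 10 applies to $K_{\mathcal O}(\tau)$ and any ball $B\subset\mathcal O$, with $c$ depending only on $d$.

**Lemma 11.** *Under (V), $\mathcal O$ contains a ball of radius $\rho$ with $h_d\rho^d>\varepsilon_dW$.*

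*Proof.* If $d\equiv3\pmod4$, then $\varepsilon_dW<0$ and any ball works.

Otherwise, note that $\xi(3/2)>0$, because $\sinh(6/5)>3/2$ and $\sqrt{13}/2>9/5$. Concavity gives $\xi(t)>1-2t/3$ on $(0,3/2]$. Using $d!=d!!\,(d-1)!!\le\frac23(d!!)^2$, we obtain

$$h_d>\frac{4(3/2)^{d-1}}{d!}\ge(3/2)^d\frac4{(d!!)^2}=(3/2)^d(2\pi)^{1-d}|B_1|^2 .$$

Multiply by $\rho^d$ and use (V) and (2). ∎

## 5. Star-shaped obstacles and thickenings

Let $0<\eta\le1/2$. Call $K$ *$\eta$-good* if every eigenvalue $\mu$ of $\alpha JK$ satisfies $|1+\mu|\ge\eta$. For such real $\mu$,

$$\log|1+\mu|\ge\log^+|\mu|-4\log(1/\eta)\min(1,|\mu|).$$

This is checked separately for $|\mu|\le\frac12$, for $\frac12\le|\mu|\le2$, and for $|\mu|\ge2$.

Sum over the eigenvalues and use (5) and Lemmas 9 and 10. If $\mathcal O$ contains a ball of radius $\rho$ and $K_{\mathcal O}(\tau)$ is $\eta$-good, we get

$$\log|s(i\tau)|\ge(h_d\rho^d-o(1))\tau^d-C\tau^{d-1}\log(1/\eta). \tag{8}$$

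**Lemma 12.** *Let $K(t)\ge0$ be trace class operators indexed by an interval. Suppose that $K(t+h)\ge(1+ch^2)K(t)$ for $h>0$, and that each $K(t)$ has at most $M$ singular values $\ge1/2$. Then the set of $t$ for which $K(t)$ is not $\eta$-good is covered by at most $M$ intervals of length $2\sqrt{\eta/c}$.*

*Proof.* Let $m_j(t)=\mu_j^{-\alpha}(K(t))$ be the moduli of the negative eigenvalues of $\alpha JK(t)$. If $K(t)$ is not $\eta$-good, then $|m_j(t)-1|<\eta$ for some $j$, and $j\le M$ by Lemma 9.

The same lemma gives $m_j(t+h)\ge(1+ch^2)m_j(t)$. If both values are within $\eta$ of $1$, then

$$1+ch^2\le\frac{1+\eta}{1-\eta}\le1+4\eta .$$

So each $j$ contributes a set of diameter at most $2\sqrt{\eta/c}$. ∎

**Proof of Theorem 1(a).** Translate so that $\mathcal O$ is star-shaped with respect to every point of $\{|y|\le a\}$. For $x\in\mathcal O$, $|y|\le a$ and $h>0$, we have $\tau x+hy\in(\tau+h)\mathcal O$. Thus $(\tau+h)\mathcal O$ contains the closed $ah$-neighbourhood of $\tau\mathcal O$. By (7) and Lemma 8,

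$$K_{\mathcal O}(\tau+h)\ge(1+a^2h^2/d)\,K_{\mathcal O}(\tau).$$

Apply Lemma 12 on $[r,r+1]$ with $\eta=e^{-\sqrt r}$. By (5), we may take $M\le Cr^{d-1}$. The exceptional set has measure $O(r^{d-1}e^{-\sqrt r/2})$. So for large $r$, there is $\tau\in[r,r+1]$ for which $K_{\mathcal O}(\tau)$ is $\eta$-good. By (8),

$$\log|s(i\tau)|\ge(h_d\rho^d-o(1))\tau^d .$$

By (2), (4) and Lemma 11, Proposition 6 applies to $s$. Now (F1) gives $(\star)$. ∎

**Proof of Theorem 2.** Take $\rho$ from Lemma 11. Choose $\delta_0$ so small that, for $\delta\le\delta_0$, the set $\mathcal O_\delta$ is a smooth obstacle and $h_d\rho^d>\varepsilon_dW(\mathcal O_\delta)$.

For each integer $k\ge1$, Lemma 8 gives

$$K_{\mathcal O_{\delta+h}}(k)\ge(1+h^2/d)K_{\mathcal O_\delta}(k).$$

Let $Z_k$ be the set of $\delta\in[0,\delta_0]$ for which $K_{\mathcal O_\delta}(k)$ is not $e^{-\sqrt k}$-good. The bound (5) is uniform in $\delta$. So by Lemma 12, $Z_k$ is covered by $O(k^{d-1})$ intervals of length $O(e^{-\sqrt k/2})$.

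Since $\sum_k k^{d-1}e^{-\beta\sqrt k/2}<\infty$ for every $\beta>0$, the set $\limsup Z_k$ has Hausdorff dimension zero. For $\delta$ outside it, (8) gives $\log|s(ik)|\ge(h_d\rho^d-o(1))k^d$ for all large integers $k$. Apply Proposition 6. ∎

## 6. Symmetric obstacles

**Proof of Theorem 1(b).** Here $J$ commutes with $S(\lambda)$ and with $K=K_{\mathcal O}(\tau)$. Let $\mathcal H=\{g:Jg=\alpha g\}$ and $f=\det S|_{\mathcal H}$. Both $f$ and the determinant on $\mathcal H^\perp$ are admissible, so $n_f\le n_s$.

By (6), $S(i\tau)=I+K$ on $\mathcal H$. Lemma 10 therefore gives

$$\log f(i\tau)=\sum_j\log\bigl(1+\mu_j^\alpha(K)\bigr)\ge\bigl(\tfrac12h_d\rho^d-o(1)\bigr)\tau^d .$$

We claim that $\theta_f(x)=\frac12Wx^d+o(x^d)$. Take the direct sum of $P$ on functions of parity $\alpha$ and the free Laplacian on functions of parity $-\alpha$. This is a black box operator with scattering matrix $S|_{\mathcal H}\oplus I$.

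On both $\mathbb T\setminus\mathcal O$ and $\mathbb T$, each parity carries half of the leading Weyl term. Indeed, Dirichlet bracketing with disjoint pairs of small cubes $Q,-Q$ gives at least half for each parity, and the total is known. So (F2) applies with $a=|\mathcal O|/2$, which proves the claim.

By (4) and Lemma 11, Proposition 6 applies to $f$. ∎

**Proof of Theorem 1(c).** Suppose that $n_s(4r)=o(r^d)$ along a sequence $r\to\infty$. Fix $0<\delta<1$.

The matrix $S(\lambda)$ preserves the eigenspaces of angular momentum $k\in\mathbb Z$ in the $(x_1,x_2)$-plane. Factor $s=f_r^{\rm lo}f_r^{\rm hi}$ into the determinants on $|k|\le\delta r$ and on $|k|>\delta r$. Both are admissible and have $o(r^d)$ zeros in the half-disc of radius $4r$. The derivatives of their phases at $0$ are bounded by the trace norm of $S'(0)$.

*Low modes.* The harmonics of degree $l$ and angular momentum $k$ have the same dimension as the homogeneous polynomials of degree $l-|k|$ in $d-2$ variables. This is at most $(l+1)^{d-3}$. By (3),

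$$\log|f_r^{\rm lo}(\lambda)|\le C(\delta r+1)(1+\log m(\lambda))^{d-1}.$$

Lemma 5 with $R=4r$ then gives $|\theta_{f_r^{\rm lo}}(r)|\le C\delta r^d+o(r^d)$, with $C$ independent of $\delta$.

*High modes.* These all have degree $l>\delta r$. Fix a closed disc $D\subset\{\operatorname{Im}z>0,\ |z|<\min(1,\delta/2C_0)\}$. For $z\in D$ and large $r$, (3) bounds the trace norm of $A(rz)$ on the high modes by

$$2\sum_{l>\delta r}p_le^{\delta r/2-l}\longrightarrow0 .$$

So $f_r^{\rm hi}(rz)\to1$ uniformly on $D$. By (4), Lemma 7 applies with $M_r=r^d$. Together with Lemma 5, it gives $\theta_{f_r^{\rm hi}}(r)=o(r^d)$.

Adding the two phases and using (2), we obtain $W\le C\delta$. Since $W>0$ and $\delta$ is arbitrary, this is a contradiction. ∎

## 7. Potentials

Let $B_0$ be a ball containing the support of $V$, and put $\mathcal E(\lambda)g=v_g|_{B_0}$. In place of (1) we have [DZ, Chapter 3]

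$$A(\lambda)=-\frac{i\lambda^{d-2}}{2(2\pi)^{d-1}}\,J\,\mathcal E(\lambda)^{t}\bigl(V-VR(\lambda)V\bigr)\mathcal E(\lambda), \tag{9}$$

where $t$ denotes the transpose. The free resolvent estimate and a Neumann series give $\|VR(\lambda)V\|\le C/|\lambda|$ for $\operatorname{Im}\lambda\ge0$ and $|\lambda|$ large. In this region, the proof of Lemma 4 gives

$$\|A(\lambda)\Pi_l\|\le e^{C_0|\lambda|-l}. \tag{10}$$

In particular, (4) holds for large $R$.

**Proof of Theorem 3(a).** If $\tau^2\ge3\|V\|_\infty$, then $\|R(i\tau)\|\le1/(2\|V\|_\infty)$. Hence, with $\pm$ the sign of $V$,

$$\pm\langle(V-VR(i\tau)V)v,v\rangle\ge\tfrac12\int|V||v|^2 .$$

By (9), $S(i\tau)=I+\alpha JK$ for a fixed sign $\alpha$ and an operator $K$ satisfying the hypothesis of Lemma 10.

Now repeat the proof of Theorem 1(b), with $W=0$. If $f$ has poles in the upper half-plane, multiply it by a fixed finite Blaschke product to remove them. This changes the phase, the zero count and $\log|f(i\tau)|$ by $O(1)$. ∎

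**Proof of Theorem 3(b).** On harmonics of degree $l$, the matrix $S(\lambda)$ is a scalar $s_l(\lambda)$. For large $l$ this function is admissible, and $|\theta_{s_l}'(0)|\le\|S'(0)\|$.

*Step 1: many modes scatter.* For large real $x$ we have the standard bound $\|\mathcal E(x)\|\le Cx^{-(d-1)/2}$. The Hilbert–Schmidt norm of $\mathcal E(x)$ is $O(1)$. By (9), $|s_l(x)-1|\le C/x$, and the term containing $R(x)$ has Hilbert–Schmidt norm $O(x^{(d-5)/2})$.

The other term has squared Hilbert–Schmidt norm

$$c_d\,x^{2d-4}\iint|\hat V(x(\omega-\omega'))|^2\,d\omega\,d\omega'\ge cx^{d-3},$$

because $|\hat V|$ is bounded below on some spherical shell. Therefore

$$\sum_lp_l|s_l(x)-1|^2\ge cr^{d-3}\qquad(r\le x\le2r).$$

Three groups of terms are negligible here:

- Those with $l<\delta r$ contribute at most $C\delta^{d-1}r^{d-3}$.
- By (10), those with $l>3C_0r$ contribute $o(1)$.
- The remaining terms with $|s_l(x)-1|<r^{-2}$ contribute $O(r^{d-5})$.

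Fix $\delta$ small. Every other term is $O(r^{d-4})$, so for each $x\in[r,2r]$ there are at least $cr$ of them. By Fubini's theorem, there is $c_1>0$ such that at least $c_1r$ degrees $l\in[\delta r,3C_0r]$ satisfy

$$\bigl|\{x\in[1,2]:|s_l(rx)-1|\ge r^{-2}\}\bigr|\ge c_1 . \tag{11}$$

*Step 2: each such mode has many zeros.* We claim there is $c_2>0$ such that $n_{s_l}(4r)\ge c_2r$ for all these $l$ and all large $r$.

Otherwise there is a sequence $r\to\infty$, with $l=l(r)$ as in Step 1, such that $n_{s_l}(4r)=o(r)$. By (10), $|s_l(rz)-1|\le e^{-\delta r/2}$ on a fixed small disc $D$ in the upper half-plane near $0$. Lemma 7 with $M_r=r$ gives $G_r(rz)=o(r)$ for $|z|\le3$.

Let $z_j$ be the zeros of $s_l$ in the half-disc of radius $4r$, and put

$$F_r(z)=(s_l(rz)-1)\prod_j\Bigl(z-\frac{\bar z_j}r\Bigr)=e^{-iG_r(rz)}\prod_j\Bigl(z-\frac{z_j}r\Bigr)-\prod_j\Bigl(z-\frac{\bar z_j}r\Bigr).$$

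This function is holomorphic and bounded by $e^{o(r)}$ on $|z|\le3$. On $D$ it is bounded by $e^{-\delta r/3}$. By the two-constants theorem, $|F_r|\le e^{-cr}$ on $[1,2]$ for some $c>0$.

On the other hand,

$$\int_1^2\sum_j\bigl|\log|x-\bar z_j/r|\bigr|\,dx=O(n_{s_l}(4r))=o(r).$$

So $|s_l(rx)-1|\le e^{-cr/2}$ for $x\in[1,2]$ outside a set of measure $o(1)$. This contradicts (11) and proves the claim.

*Step 3: counting.* Each of these $c_1r$ degrees has multiplicity $p_l\ge cr^{d-2}$. Summing over them and using (F1),

$$N(4r)\ge\sum_lp_l\,n_{s_l}(4r)-O(1)\ge cr^d .\qquad∎$$
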